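\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bb}{\mathbf b}
\newcommand{\bk}{\mathbf k}
\newcommand{\br}{\mathbf r}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Gross--Pitaevskii and Euler dynamics of the dilute Bose gas\\ in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
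\maketitle

\begin{abstract}
We study the Schr\"odinger dynamics of bosons in three dimensions with a fixed repulsive short range interaction, at small density and in a box of arbitrary size. We prove that it follows the Gross--Pitaevskii equation, with an error per unit volume which is a power of the density and does not depend on the box. Hard spheres and solutions with vortices are allowed. For $C^1$ interactions we also derive the compressible Euler equations, up to their first singularity. The hydrodynamic limit may be taken at fixed density, before the dilute limit, and no ergodic hypothesis is made.
\end{abstract}

\section{Introduction}

At low energy a gas of many bosons should behave like a classical field. For weak long range forces this is the mean field limit, and the field solves the Hartree equation. Ammari and Nier \cite{AN} proved it for Coulomb type potentials in a phase-space form: Wigner measures are carried along by the Hartree flow. In actual condensates the forces are strong and of short range. The field should then solve the Gross--Pitaevskii equation, and on larger scales the gas should move like a compressible fluid. Both statements concern a gas with a given interaction and a given small density, which may be arbitrarily large.

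The static theory has reached this regime. See \cite{Dy,LY,FS} for the energy and the recent preprint \cite{OA} for condensation. To our knowledge the dynamical theory has not. The Gross--Pitaevskii equation was derived by Erd\H os, Schlein and Yau \cite{ESY}, and with rates in \cite{Pi,BOS,BS}. These works treat integrable potentials and a gas whose size is comparable to the healing length, so that the density vanishes as the number of particles grows. Large volumes were considered in \cite{DFPP,PPS} for mean field potentials, with a density tied to the volume. The Euler equations were obtained from bosonic dynamics in \cite{CSWZ,CSZ,CLS}, in joint limits where the gas has to become dilute much faster than it becomes large. Derivations of the Euler equations at fixed density use either a noise \cite{OVY} or an unproved ergodic hypothesis \cite{NY}.

The purpose of this article is to remove every relation between the density and the volume.

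\bigskip
Let $\Lambda=(\R/L\mathbb Z)^3$ with $L\ge1$. For $n$ bosons in $\Lambda$, set
\[
H^{(n)}_\e=\e\sum_{i=1}^n-\Delta_{x_i}+\e\sum_{i<j}v_\e(x_i-x_j),\qquad v_\e(x)=\e^{-2}v(x/\e).
\]
On the Fock space put $H_\e=\bigoplus_nH_\e^{(n)}$, $\mathbf N=\bigoplus_n\e n$ and $\Psi_t=e^{-itH_\e/\e}\Psi$. This is the setting of \cite{AN} with the pair potential $\e^{-3}v(x/\e)$. We consider states with $\mathbf N$ of order $L^3$. After the dilation $x\mapsto x/\e$, they describe a gas with the fixed potential $v$ and a density of order $\e^2$, in a box of side $L/\e$. The limit $L\to\infty$ at fixed $\e$ is therefore the thermodynamic limit.

We always assume
\begin{itemize}
\item[(A1)] $v$ is radial, nonnegative, not almost everywhere zero, and vanishes for $|x|>1$. It is bounded, except possibly on a hard core $\{|x|\le r_0\}$, where it equals $+\infty$.
\end{itemize}
For the second theorem we add
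\begin{itemize}
\item[(A2)] $v\in C^1(\R^3)$ and $v(0)>0$.
\end{itemize}
Let $\mathfrak a>0$ be the scattering length of $v$ and $g=8\pi\mathfrak a$. The Gross--Pitaevskii equation and its energy are
\begin{equation}\label{GP}
i\partial_t\varphi=-\Delta\varphi+g|\varphi|^2\varphi,\qquad E(\varphi)=\int_\Lambda|\nabla\varphi|^2+\frac g2|\varphi|^4 .
\end{equation}

We identify the Fock space with $L^2(dX)$, where $X$ runs over the finite subsets of $\Lambda$ and
\[
\int\Phi(X)\,dX=\sum_{n\ge0}\frac{\e^{-n}}{n!}\int_{\Lambda^n}\Phi(\{x_1,\dots,x_n\})\,dx_1\cdots dx_n .
\]
The annihilation operator, normalized by $[a(x),a^*(y)]=\e\delta(x-y)$, is given by
\[
(a(y)\Psi)(X)=\Psi_X(y):=\Psi(X\cup\{y\}).
\]
A \emph{state} is a unit vector $\Psi$ with $\langle H_\e+\mathbf N\rangle<\infty$, where $\langle\,\cdot\,\rangle$ is the expectation in $\Psi$. Its reduced density matrix, density and current are
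\[
\gamma(y,y')=\int\Psi_X(y)\overline{\Psi_X(y')}\,dX,\qquad \nu(y)=\gamma(y,y),\qquad j=\int\Im(\overline{\Psi_X}\nabla\Psi_X)\,dX .
\]
The distance from $\Psi_t$ to a classical field $\varphi_t$ is measured by
\[
\cW(t)=\int_\Lambda\|(a(y)-\varphi_t(y))\Psi_t\|^2\,dy .
\]

\begin{thm}\label{thA}
Assume (A1). Let $\varphi$ solve \eqref{GP} on $[0,T]\times\Lambda$, with all its space derivatives of order at most $4$ bounded by $M$. Let $\Psi$ be a state such that, for some $s\in[0,1]$,
\[
\cW(0)\le s^2L^3,\qquad \langle H_\e\rangle\le E(\varphi_0)+sL^3 .
\]
Then for $\e\le\e_0$ and $t\in[0,T]$,
\[
\cW(t)\le Ce^{Ct}\,(s+\e^{1/12})\,L^3 .
\]
The constants $C$ and $\e_0$ depend only on $v$ and $M$. In particular they do not depend on $L$.
\end{thm}

The second result needs no reference phase. It applies to states with a fixed number of particles, and it reaches the hydrodynamic time scale. For a function $\rho\ge0$ and a complex vector field $\bb=\br+i\bk$, define the modulated energy
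\begin{equation}\label{defE}
\cE=\int dX\int_\Lambda\Big(|(\nabla-\bb)\Psi_X|^2+\frac12V_X|\Psi_X|^2\Big)-g\int_\Lambda\rho\nu+\frac g2\int_\Lambda\rho^2,
\end{equation}
where $V_X(y)=\sum_{x\in X}v_\e(y-x)$. We consider smooth pairs $(\rho,\bb)$ on $[0,T]\times\Lambda$ of two types.
\begin{itemize}
\item[(G)] $\rho=|\varphi|^2\ge1/M$ and $\bb=\nabla\varphi/\varphi$, where $\varphi$ solves \eqref{GP}.
\item[(E)] $\br=0$, and $(\rho,\bk)$ solves the compressible Euler equations
\begin{equation}\label{Euler}
\partial_t\rho+2\dv(\rho\bk)=0,\qquad\partial_t\bk+2(\bk\cdot\nabla)\bk+g\nabla\rho=0 .
\end{equation}
\end{itemize}
In \eqref{Euler} the velocity is $2\bk$ and the pressure is $g\rho^2$. Vorticity and vacuum are allowed.

\begin{thm}\label{thB}
Assume (A1) and (A2). Let $(\rho,\bb)$ be of type (G) or (E), and suppose that for some $h\in(0,1]$
\[
\rho+|\nabla\rho|+|\bb|\le M,\qquad|\nabla\bk|+|\nabla^2\bk|+|\partial_t\nabla\bk|\le Mh .
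\]
In case (G) put $h_*=0$. In case (E) put $h_*=h$ and suppose also that $|\nabla^3\bk|\le Mh^3$. Let $\Psi$ be a state with $\cE(0)\le sL^3$, where $s\in[0,1]$. Set
\[
\beta(t)^2=Ce^{Cht}\,(s+\e^{1/12}+h_*^2).
\]
Then for $\e\le\e_0$ and $t\in[0,T]$,
\[
\cE(t)\le\beta(t)^2L^3,\qquad\|\nu_t-\rho_t\|_{L^1}+\|j_t-\rho_t\bk_t\|_{L^1}\le\beta(t)L^3 .
\]
In case (G), moreover, for every $z\in\R^3$,
\[
\int_\Lambda\big|\gamma_t(y+z,y)-\varphi_t(y+z)\overline{\varphi_t(y)}\big|\,dy\le(1+|z|)\,\beta(t)L^3 .
\]
The constants $C$ and $\e_0$ depend only on $v$ and $M$.
\end{thm}

The choice $h=1/L$ gives the hydrodynamic limit.

\begin{cor}\label{corE}
Assume (A1) and (A2). Let $(\bar\rho,\bar\bk)$, with $\bar\rho\ge0$, be a smooth solution of \eqref{Euler} on $[0,T]\times\mathbb T^3$, where $\mathbb T^3=(\R/\mathbb Z)^3$. Define $\cE$ with $(\rho,\bk)(t,x)=(\bar\rho,\bar\bk)(t/L,x/L)$ and $\br=0$. If $\cE(0)\le sL^3$ with $s\in[0,1]$ and $\e\le\e_0$, then
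\[
\sup_{\tau\le T}\Big(\|\nu_{L\tau}(L\,\cdot)-\bar\rho_\tau\|_{L^1(\mathbb T^3)}+\|j_{L\tau}(L\,\cdot)-\bar\rho_\tau\bar\bk_\tau\|_{L^1(\mathbb T^3)}\Big)\le C\,(s+\e^{1/12}+L^{-2})^{1/2},
\]
where $C$ and $\e_0$ depend only on $v$, $T$ and the solution.
\end{cor}

Section~\ref{se.ex} constructs initial states with $s=C\e^{1/12}$ for Theorem~\ref{thA} and for case (G), and with $s=C(\e^{1/12}+L^{-2/3})$ for the corollary. One may thus let $L\to\infty$ first and $\e\to0$ afterwards, or take the two limits together in any way.

Both proofs compare the conserved energy with its linearization at the classical solution. There are two obstacles. A finite part of the energy is stored in pair correlations at the scale $\e$, and in a large box some regions may be dense or hot. We freeze all particles but one and single out the isolated ones. Near an isolated particle, the wave function is compared with the zero energy scattering solution. The energy found anywhere else is part of the modulated energy itself. In the momentum flux there remains a term which is linear in the deviation from the scattering solution, hence too large for Gronwall's lemma. It turns out to be the time derivative of a small two-body observable, and this fact replaces the ergodic hypothesis. Every error is bounded by $\e^{1/12}(\langle H_\e+\mathbf N\rangle+L^3)$, which is conserved and extensive.

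Several ingredients come from earlier work. The scheme is a zero temperature form of the relative entropy method of \cite{OVY,NY}. Modulated energies of the type \eqref{defE} appear in \cite{Br,BGL} for partial differential equations and in \cite{GoPa,CSZ} for many-body dynamics. The softened potential and the nearest neighbour factor are due to Dyson \cite{Dy}; see also \cite{LY}. Adding a pair correction to a Gronwall functional is an idea of Pickl \cite{Pi}.

\bigskip\noindent\textbf{Outline:} Section~\ref{se.apriori} contains the estimates at a fixed time. Theorem~\ref{thA} is proved in Section~\ref{se.GP}, and Theorem~\ref{thB} in Section~\ref{se.Euler}. Section~\ref{se.compl} gives examples, the consequence for Wigner measures, and the questions left open. The one-particle inequalities are proved in the appendix.

\section{Well defined dynamics and a priori estimates}\label{se.apriori}

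\subsection{The Hamiltonian}
The definition of $dX$ gives the Mecke formula
\begin{equation}\label{Mecke}
\int\e\sum_{x\in X}\Phi(x,X\setminus x)\,dX=\int dX\int_\Lambda\Phi(y,X)\,dy .
\end{equation}
Throughout we write $u=\Psi_X$. By \eqref{Mecke},
\[
\langle H_\e\rangle=\int dX\int|\nabla u|^2+\frac12V_X|u|^2,\qquad\langle\mathbf N\rangle=\int\|u\|_2^2\,dX .
\]
The first expression is a closed quadratic form, and it defines $H_\e$. When there is a hard core, all wave functions vanish on it, and $\infty\cdot0=0$. The quantity
\[
\cA=\langle H_\e+\mathbf N\rangle+L^3
\]
is conserved. Constants $C$ and symbols $O(\cdot)$ depend only on $v$ and $M$, and $\e$ is small.

Time derivatives are computed for vectors in the operator domain with finitely many nonzero sectors. After integration in time, the resulting identities are continuous in the form norm of $H_\e+\mathbf N$, which the evolution preserves. They therefore hold for every state, and we understand them in this integrated sense.

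\subsection{Isolated particles}
Fix the scales
\[
\eta=\e^{1/12},\qquad R=\eta^3,\qquad\ell=(\eta^2\e)^{1/3}.
\]
Then $\e\ll\ell\ll R\ll1$, and
\[
\e\ell^{-3}=\eta^{-2},\qquad\e R^{-3}=\eta^3,\qquad\e/\ell\le\eta^2 .
\]
Let $B_x$ be the ball of centre $x$ and radius $\ell$, and let $\|\cdot\|_{B_x}$ be its $L^2$ norm. Put
\[
q_x(u,u')=\int_{B_x}\nabla\bar u\cdot\nabla u'+\frac12v_\e(\cdot-x)\bar uu',\qquad e_x(u)=q_x(u,u).
\]
Let $U$ be a smooth radial probability density supported in $\{\ell/2\le|z|\le\ell\}$, with $U+\ell|\nabla U|\le C\ell^{-3}$. We write $U_x=U(\cdot-x)$, and similarly for other functions. The next two lemmas are proved in the appendix.

\begin{lem}\label{le.f}
There are a number $g_\e=g+O(\e/\ell)$ and a radial nondecreasing Lipschitz function $0\le f\le1$, equal to $0$ on the hard core and to $1$ for $|z|\ge\ell$, such that
\begin{equation}\label{scat}
q_x(f_x,u)=\frac{\e g_\e}2\int U_xu
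\end{equation}
for every $u\in H^1(B_x)$ vanishing on the core. One has $1-f\le C\e/|z|$ and $|\nabla f|\le C\e(\e+|z|)^{-2}$. Under (A2), also $f\ge1/C$ and $|\nabla^2f|\le C\e(\e+|z|)^{-3}$.
\end{lem}

In particular $e_0(f)=\frac g2\e+O(\e^2/\ell)$ and $\|1-f\|_2^2\le C\e^2\ell$.

\begin{lem}\label{le.Dyson}
For a finite set $Y$ and $\e\le r\le5\ell$,
\begin{equation}\label{Dyson}
\int_{\dist(y,Y)\le r}|u|^2\le\frac{Cr^3}\e\int_{\dist(y,Y)\le2r}|\nabla u|^2+V_Y|u|^2 .
\end{equation}
For a single ball,
\begin{equation}\label{ball}
\eta^{-2}\|u\|_{B_x}^2+\|u\nabla f_x\|^2_{B_x}\le Ce_x(u).
\end{equation}
If $c$ is the mean of $\phi$ for a probability density on $B_x$ bounded by $C\ell^{-3}$, then
\begin{equation}\label{Hardy}
\int_{B_x}|y-x|^{-2}|\phi(y)-c|^2\,dy\le C\|\nabla\phi\|_{B_x}^2 .
\end{equation}
\end{lem}

For $x\in X$ set
\[
\theta_x=\min\big\{1,\ (\dist(x,X\setminus x)/\ell-4)_+\big\}.
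\]
We call $x$ \emph{isolated} if $\theta_x=1$. The isolated points form the set $X^\circ$, and $X^\bullet=X\setminus X^\circ$. The balls $B_x$ with $\theta_x>0$ are disjoint, and $V_X=v_\e(\cdot-x)$ in each of them. By \eqref{Mecke} and \eqref{Dyson},
\begin{equation}\label{rare}
\int\sum_{\theta_x>0}e_x(u)\,dX\le\cA,\qquad
\langle\e|X^\bullet|\rangle=\int dX\int_{\dist(y,X)<5\ell}|u|^2\le C\eta^2\cA .
\end{equation}

Partition $\Lambda$ into congruent cubes $Q$ with side between $R$ and $2R$. For $y\in Q$ define
\[
n_X(y)=\frac{\e\,|X\cap Q|}{|Q|},\qquad m_X(y)=\frac{\e\,|X^\circ\cap Q|}{|Q|}.
\]
Isolated points are $5\ell$-separated, so $m_X\le C\eta^{-2}$.

\begin{lem}\label{le.hom}
For every $X$ and every $G\in W^{1,1}(\Lambda)$,
\[
\Big|\e\sum_{x\in X^\circ}\int U_xG-\int m_XG\Big|\le C\eta\|\nabla G\|_{L^1}.
\]
\end{lem}
\begin{proof}
The function $\e\sum_{x\in X^\circ\cap Q}U_x-m_X1_Q$ has integral zero, is bounded by $C\eta^{-2}$, and is supported in the doubled cube $2Q$. By Poincar\'e's inequality its integral against $G$ is at most $C\eta^{-2}R\int_{2Q}|\nabla G|$. Sum over $Q$.
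\end{proof}

Given $\rho\ge0$ with $\rho+|\nabla\rho|\le C$, set
\[
\pi_X=(m_X-\rho)^2+m_X(n_X-m_X)\ge0,\qquad\cY=\Big\langle\int\pi_X\Big\rangle,
\]
and, for a weight $\chi$,
\[
\cP[\chi]=\int dX\;\e\sum_{x\in X^\circ}\int U_x\,\chi\,|u|^2 .
\]

\begin{lem}\label{le.dens}
If $|\chi|+|\nabla\chi|\le C$, then
\begin{align}
\int\chi\nu&=\Big\langle\int\chi m_X\Big\rangle+O(\eta\cA),\label{dens1}\\
\cP[\chi]&=\int\chi(2\rho\nu-\rho^2)+\Big\langle\int\chi\pi_X\Big\rangle+O(\eta\cA).\label{dens2}
\end{align}
\end{lem}
\begin{proof}
We have $\int\chi\nu=\langle\e\sum_{x\in X}\chi(x)\rangle$. Replacing $\chi$ by its mean on each cube gives $\langle\int\chi n_X\rangle+O(R\cA)$. Since $\int(n_X-m_X)=\e|X^\bullet|$, \eqref{dens1} follows from \eqref{rare}.

Lemma~\ref{le.hom} with $G=\chi|u|^2$ and formula \eqref{Mecke} give
\[
\cP[\chi]=\Big\langle\e\sum_{y\in X}\chi(y)\,m_{X\setminus y}(y)\Big\rangle+O(\eta\cA).
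\]
The points which become isolated when $y$ is removed are $5\ell$-separated and lie within $5\ell$ of $y$. Their number is bounded, so $|m_{X\setminus y}-m_X|\le C\e R^{-3}$. Replacing $\chi$ by its mean on each cube changes each term of the sum by at most $CR\eta^{-2}=C\eta$. Hence $\cP[\chi]=\langle\int\chi m_Xn_X\rangle+O(\eta\cA)$. Finally $m_Xn_X=\pi_X+2\rho m_X-\rho^2$, and we apply \eqref{dens1} to $\chi\rho$.
\end{proof}

\subsection{Coercivity of the modulated energy}
Let $F=\prod_{x\in X^\circ}f_x$ and
\[
D_Xu=(\nabla-\bb)u-\frac{\nabla F}Fu=F(\nabla-\bb)\frac uF,\qquad
\cX=\int dX\int|D_Xu|^2+\frac12V_{X^\bullet}|u|^2 .
\]
Outside the balls around isolated points, $F=1$. All the modulated kinetic energy and all the potential energy located there are thus counted in $\cX$.

\begin{prop}\label{pr.coer}
Let $\rho+|\nabla\rho|+|\bb|\le C$, and assume either $\bb=0$ or (A2). Then
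\begin{equation}\label{coer}
\cE=\cX+\frac g2\cY+O(\eta\cA),\qquad\cA\le C(\cE_++L^3).
\end{equation}
\end{prop}
\begin{proof}
Write $u=F\phi$, so that $(\nabla-\bb)u=D_Xu+\phi\nabla F$. Expand the square and test \eqref{scat} against $F|\phi|^2$. This gives
\[
\int|(\nabla-\bb)u|^2+\frac12V_{X^\circ}|u|^2=\int|D_Xu|^2+\sum_{x\in X^\circ}\int\Big(\frac{\e g_\e}2U_x-2\br\cdot\nabla f_x\Big)\frac{|u|^2}{f_x}.
\]
With a hard core we have $\bb=0$. The identity then holds for $u$ vanishing near the isolated cores, and it extends by density.

By \eqref{ball}, the term containing $\br$ is $O(\eta e_x(u))$, and $\e\int U_x|u|^2\le Ce_x(u)$. On the support of $U_x$ we have $g_\e/f_x=g+O(\e/\ell)$. The first integral in \eqref{defE} therefore equals $\cX+\frac g2\cP[1]+O(\eta\cA)$, and \eqref{dens2} gives the first claim.

By \eqref{dens1} and the first claim,
\[
\langle\mathbf N\rangle\le\cY+CL^3+C\eta\cA\le C(\cE_++L^3+\eta\cA).
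\]
Also $\langle H_\e\rangle\le2\cE+C\langle\mathbf N\rangle$. The second claim follows for small $\e$.
\end{proof}

\section{Derivation of the Gross--Pitaevskii dynamics}\label{se.GP}

In this section $\bb=0$ and $\rho=|\varphi|^2$. The scalar product $(\cdot,\cdot)$ of $L^2(\Lambda)$ is antilinear in its first argument. Set
\[
\alpha(y)=\langle a(y)\rangle=\int\overline{\Psi(X)}\,u(y)\,dX,\qquad\delta=\alpha-\varphi,\qquad w=u-\varphi\Psi(X).
\]
Then $\cW=\int\|w\|_2^2\,dX\ge\|\delta\|_2^2$, and
\begin{equation}\label{nuexp}
\nu=\rho+2\Re(\bar\varphi\delta)+\int|w|^2\,dX .
\end{equation}

\subsection{The equation for the dressed field}
Let $\tilde F(y)=f(\dist(y,X))$, where $f$ is regarded as a function of the radius. Thus $\tilde F=\min_{x\in X}f_x$.

\begin{prop}\label{pr.field}
Let $\zeta(t,y)$ satisfy $|\zeta|+|\nabla\zeta|+|\partial_t\zeta|\le C$, and set
\[
\mathcal I=\int dX\;\overline{\Psi(X)}\int\bar\zeta\tilde Fu .
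\]
Then $\mathcal I=(\zeta,\alpha)+O(\eta\cA)$, and
\[
i\dot{\mathcal I}=i(\partial_t\zeta,\alpha)+(\nabla\zeta,\nabla\alpha)+g\int dX\;\overline{\Psi(X)}\int\bar\zeta m_Xu+O(\eta\cA).
\]
\end{prop}
\begin{proof}
We have $\|1-\tilde F\|_2^2\le C\e^2\ell|X|$, hence
\begin{equation}\label{Fone}
\int|\Psi(X)|\,\|1-\tilde F\|_2\,\|u\|_{H^1}\,dX\le C(\e\ell)^{1/2}\cA .
\end{equation}
This proves the first claim.

The function $\tilde F$ is Lipschitz in all variables and vanishes when $y$ enters a hard core. So in each sector the map $\Psi(X)\mapsto\zeta(y)\tilde F(y)\Psi(X)$ and its adjoint preserve the form domains, and $\dot{\mathcal I}$ can be computed with the quadratic forms. The interactions inside $X$ cancel. Apart from the term with $\partial_t\zeta$, we find for $i\dot{\mathcal I}$
\[
\int dX\int\Big[\bar\Psi\,\nabla(\bar\zeta\tilde F)\cdot\nabla u+\bar\Psi\,V_X\bar\zeta\tilde Fu+\bar\zeta\sum_{x\in X}\nabla_x\tilde F\cdot(\bar\Psi\nabla_xu-u\nabla_x\bar\Psi)\Big]dy .
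\]
By \eqref{Fone}, the terms with $\partial_t\zeta$ and $\nabla\zeta$ give $i(\partial_t\zeta,\alpha)+(\nabla\zeta,\nabla\alpha)+O(\eta\cA)$.

Let $C_x$ be the set of $y\in B_x$ whose nearest point in $X$ is $x$. On $C_x$ we have $\nabla_y\tilde F=-\nabla_x\tilde F=\nabla f_x$, and the other derivatives of $\tilde F$ vanish. The remaining terms are therefore $\int\sum_x(J_x+J_x')\,dX$, with
\begin{align*}
J_x&=\bar\Psi\int_{C_x}\bar\zeta\,\nabla f_x\cdot(\nabla_y-\nabla_x)u+\bar\Psi\int\bar\zeta\,v_\e(\cdot-x)\tilde Fu,\\
J_x'&=\nabla_x\bar\Psi\cdot\int_{C_x}\bar\zeta u\nabla f_x .
\end{align*}
Since $\|\nabla f\|_2^2\le C\e$, the Cauchy--Schwarz inequality and \eqref{rare} give
\begin{equation}\label{Jprime}
\int\sum_x\big(|\nabla_x\Psi|+|\Psi|\big)\int_{C_x}|u||\nabla f_x|\,dy\,dX\le C\cA^{1/2}(\eta^2\cA)^{1/2}=C\eta\cA .
\end{equation}
This disposes of $J'_x$.

\emph{Points which are not isolated.} Since $\tilde F\le f_x$, we have $|J_x|\le C\e^{1/2}|\Psi|\,\tilde e_x^{1/2}$, where
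\[
\tilde e_x=\int_{C_x}\big(|\nabla_yu|^2+|\nabla_xu|^2\big)+\int v_\e(\cdot-x)|u|^2 .
\]
We claim that $\int\sum_x\tilde e_x\,dX\le C\cA$. Only the term with $\nabla_x$ needs an argument. By \eqref{Mecke} it is at most $\int\e\sum_xk_x|\nabla_x\Psi|^2\,dX$, where $k_x$ is the number of points within distance $\ell$ whose nearest neighbour is $x$. Two such points subtend an angle at least $\pi/3$ at $x$, so $k_x\le C$. This proves the claim, and with \eqref{rare} we obtain
\[
\int\sum_x(1-\theta_x)|J_x|\,dX\le C\langle\e|X^\bullet|\rangle^{1/2}\cA^{1/2}\le C\eta\cA .
\]

\emph{Points with $\theta_x>0$.} Here $C_x=B_x$, and $\tilde F=f_x$ on $B_x$. Write $\nabla_y-\nabla_x=2\nabla_y-(\nabla_x+\nabla_y)$ and apply \eqref{scat} to $\bar\zeta u$:
\[
J_x=\e g_\e\bar\Psi\int U_x\bar\zeta u-2\bar\Psi\int u\,\nabla\bar\zeta\cdot\nabla f_x-\bar\Psi\int\bar\zeta\,\nabla f_x\cdot(\nabla_x+\nabla_y)u .
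\]
The second term is covered by \eqref{Jprime}. Multiply the third by $\theta_x$, integrate in $X$, and integrate by parts. The operator $\nabla_x+\nabla_y$ annihilates $\nabla f(y-x)$. When it falls on $\bar\Psi$ or $\bar\zeta$, we use \eqref{Jprime} again. When it falls on $\theta_x$, we use $|\nabla_x\theta_x|\le1/\ell$ and
\[
\Big|\int\bar\zeta u\nabla f_x\Big|=\Big|\int(1-f_x)\nabla(\bar\zeta u)\Big|\le C\e\ell^{1/2}\|u\|_{H^1(B_x)} .
\]
The total contribution of this last case is $O((\e/\ell)^{1/2}\cA)$.

By \eqref{ball}, the first term is bounded by $C\e^{1/2}|\Psi|\,e_x(u)^{1/2}$. By \eqref{rare} we may then drop the points with $0<\theta_x<1$ and replace $g_\e$ by $g$, at the cost $O(\eta\cA)$. Lemma~\ref{le.hom} with $G=\bar\zeta u$ concludes the proof, because $\|\nabla G\|_{L^1}\le CL^{3/2}\|u\|_{H^1}$.
\end{proof}

\subsection{The relative energy}
Put $\zeta=i\partial_t\varphi+\varphi=-\Delta\varphi+g\rho\varphi+\varphi$. It satisfies the assumption of Proposition~\ref{pr.field}. Define
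\[
\mathcal K=\langle H_\e+\mathbf N\rangle-E(\varphi)-\|\varphi\|_2^2-2\Re(\zeta,\delta).
\]

\begin{lem}\label{le.K}
We have $\mathcal K\ge\cW+\frac g2\cY-C\eta\cA$.
\end{lem}
\begin{proof}
Compare $D_Xu$ with $F\Psi(X)\nabla\varphi$. Since $F\le1$,
\[
\cX\ge2\Re\int dX\;\bar\Psi\int\nabla\bar\varphi\cdot(F\nabla u-u\nabla F)-\|\nabla\varphi\|_2^2 .
\]
By \eqref{Fone} and \eqref{Jprime}, we may replace $F\nabla u-u\nabla F$ by $\nabla u$ at the cost $O(\eta\cA)$. Thus
\[
\cX\ge\|\nabla\varphi\|_2^2+2\Re(-\Delta\varphi,\delta)-C\eta\cA .
\]
By \eqref{defE} and \eqref{nuexp},
\begin{gather*}
\langle H_\e\rangle=\cE+g\int\rho\nu-\frac g2\int\rho^2\ge\cE+\frac g2\int\rho^2+2g\Re(\rho\varphi,\delta),\\
\langle\mathbf N\rangle=\|\varphi\|_2^2+2\Re(\varphi,\delta)+\cW .
\end{gather*}
Add these relations and use \eqref{coer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
The assumptions give $\cA\le CL^3$ and $\mathcal K(0)\le CsL^3$. Decompose
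\[
m_Xu=(m_X-\rho)w+\rho u+\varphi(m_X-\rho)\Psi(X),
\]
and insert this in Proposition~\ref{pr.field}. The first term contributes $O(\cY^{1/2}\cW^{1/2})$. The third is evaluated with \eqref{dens1} and \eqref{nuexp}. We obtain
\[
\int dX\;\bar\Psi\int\bar\zeta m_Xu=\big(\zeta,\ \rho\varphi+\rho\delta+2\varphi\Re(\bar\varphi\delta)\big)+O(\cW+\cY+\eta\cA).
\]
Let $\mathcal L\delta=-\Delta\delta+g\rho\delta+2g\varphi\Re(\bar\varphi\delta)$. This operator is symmetric for $\Re(\cdot,\cdot)$. Subtracting \eqref{GP}, we get
\[
\frac d{dt}\Re\big[\mathcal I-(\zeta,\varphi)\big]=\Re\big(\partial_t\zeta+\mathcal L(i\zeta),\,\delta\big)+O(\cW+\cY+\eta\cA).
\]
Both $\partial_t\varphi$ and $i\varphi$ solve the linearized equation $i\partial_t\psi=\mathcal L\psi$. Hence so does $i\zeta=i\varphi-\partial_t\varphi$, which means that $\partial_t\zeta+\mathcal L(i\zeta)=0$.

Now $\mathcal I-(\zeta,\varphi)=(\zeta,\delta)+O(\eta\cA)$, and the other terms of $\mathcal K$ are conserved. Therefore
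\[
\mathcal K(t)\le\mathcal K(0)+C\eta\cA+C\int_0^t(\cW+\cY+\eta\cA)\,dt' .
\]
Lemma~\ref{le.K} and Gronwall's lemma give the theorem.
\end{proof}

\section{Derivation of the Euler dynamics}\label{se.Euler}

We now work under the assumptions of Theorem~\ref{thB}. Let $S$ be the symmetric part of $\nabla\bk$. The modulated momentum flux, tested against $S$, is
\begin{equation}\label{Sigma}
\Sigma=\int dX\int\Big[S\,\overline{(\nabla-\bb)u}\cdot(\nabla-\bb)u-\frac14\sum_{x\in X}\big(\bk(y)-\bk(x)\big)\cdot\nabla v_\e(y-x)\,|u|^2\Big]dy .
\end{equation}
The main step is to show that, up to a time derivative, this flux is the pressure.

\begin{prop}\label{pr.flux}
There is a function $\cB(t)=O(h\eta\cA)$ such that
\[
\Sigma=\frac g4\cP[\dv\bk]-\frac12\dot\cB+O\big(h(\cX+\eta\cA)\big).
\]
\end{prop}

We first deduce the theorem from it.

\subsection{Evolution of the modulated energy}

\begin{lem}\label{le.dE}
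We have
\[
\dot\cE=-4\Sigma+g\int(2\rho\nu-\rho^2)\dv\bk+O(h_*^3\cA).
\]
\end{lem}
\begin{proof}
Put $P=|\br|^2+\dv\br$, $\mu=|\bk|^2+P-g\rho$ and $D_t=\partial_t+2\bk\cdot\nabla$. In both cases (G) and (E),
\begin{equation}\label{Madelung}
D_t\rho=-2\rho\dv\bk,\qquad D_t\bk=\nabla(P-g\rho).
\end{equation}
Expanding the square in \eqref{defE} gives
\begin{equation}\label{Eexp}
\cE=\langle H_\e\rangle-2\int\bk\cdot j+\int\mu\nu+\frac g2\int\rho^2 .
\end{equation}
Let $T_{ab}=\int\Re(\partial_a\bar u\,\partial_bu)\,dX$. The local conservation laws are $\partial_t\nu+2\dv j=0$ and
\[
\int\bk\cdot\partial_tj=\int\Big(2S:T-\frac12\nu\Delta\dv\bk\Big)-\frac12\int dX\int\sum_x\big(\bk(y)-\bk(x)\big)\cdot\nabla v_\e(y-x)|u|^2 .
\]
Moreover
\[
S:T=\int S\,\overline{(\nabla-\bb)u}\cdot(\nabla-\bb)u\,dX+S\br\cdot\nabla\nu+2S\bk\cdot j-(S\br\cdot\br+S\bk\cdot\bk)\nu .
\]
Differentiating \eqref{Eexp}, we find
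\begin{align*}
\dot\cE={}&-4\Sigma-g\int\rho^2\dv\bk+\int j\cdot\big(2\nabla\mu-2\partial_t\bk-8S\bk\big)\\
&+\int\nu\,\big(\partial_t\mu+4S\bk\cdot\bk+\Delta\dv\bk+4\dv(S\br)+4S\br\cdot\br\big).
\end{align*}
Since $4S\bk=2(\bk\cdot\nabla)\bk+\nabla|\bk|^2$, the coefficient of $j$ vanishes by \eqref{Madelung}. The same equations show that the coefficient of $\nu$ is
\[
2g\rho\dv\bk+\big[D_tP+\Delta\dv\bk+4\dv(S\br)+4S\br\cdot\br\big].
\]
In case (E) the bracket is $\Delta\dv\bk=O(h^3)$.

In case (G) we have $\nabla\bk=S$ and $\br=\frac12\nabla\log\rho$, so $D_t\br=-\nabla\dv\bk-2S\br$. Hence
\[
D_t|\br|^2=-2\br\cdot\nabla\dv\bk-4S\br\cdot\br,\qquad D_t\dv\br=-\Delta\dv\bk-2\dv(S\br)-2S:\nabla\br .
\]
Since $\dv(S\br)=\br\cdot\nabla\dv\bk+S:\nabla\br$, the bracket vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}]
By \eqref{coer}, $\cA\le CL^3$. Combine Lemma~\ref{le.dE}, Proposition~\ref{pr.flux}, and \eqref{dens2} with $\chi=h^{-1}\dv\bk$. This gives
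\[
\frac d{dt}(\cE-2\cB)\le Ch\big(\cX+\cY+(\eta+h_*^2)\cA\big).
\]
By \eqref{coer} and Gronwall's lemma,
\[
|\cE|+\cX+\cY\le Ce^{Cht}(s+\eta+h_*^2)L^3 .
\]

It remains to estimate the observables. The mean of $\nu$ over each cube $Q$ is $\langle n_X\rangle$, and $\|\nabla\nu\|_{L^1}\le\cA$. With \eqref{rare} this gives
\[
\|\nu-\rho\|_{L^1}\le C(R+\eta^2)\cA+L^{3/2}\cY^{1/2}.
\]
Next, $j-\nu\bk=\int\Im(\bar u\,D_Xu)\,dX$, whose $L^1$ norm is at most $(\cA\cX)^{1/2}$.

In case (G), the function $u/(F\varphi)$ has gradient $D_Xu/(F\varphi)$. It differs from $u/\varphi$ only in the balls $B_x$ with $x\in X^\circ$. Hence, by \eqref{rare},
\[
\int\Big\|\frac u\varphi(\cdot+z)-\frac u\varphi\Big\|_2^2\,dX\le C(|z|^2\cX+\eta^2\cA).
\]
By the Cauchy--Schwarz inequality, $\gamma(y+z,y)-\nu(y)\varphi(y+z)/\varphi(y)$ has $L^1$ norm at most $C\cA^{1/2}(|z|^2\cX+\eta^2\cA)^{1/2}$. Replacing $\nu$ by $\rho$ gives the last claim.
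\end{proof}

Corollary~\ref{corE} is case (E) with $h=1/L$ and $t\le LT$. The rest of the section proves Proposition~\ref{pr.flux}.

\subsection{Collisions of three or more particles}
The following estimate is a local form of Ruelle's superstability argument \cite{Ru}.

\begin{lem}\label{le.crowd}
We have
\[
\e^{-2}\int dX\int\#\{x\in X^\bullet:|x-y|\le\e\}\,|u(y)|^2\,dy\le C(\cX+\eta\cA).
\]
\end{lem}
\begin{proof}
Call an ordered pair $(y,x)$ of distinct points of $X$ \emph{crowded} if $|x-y|\le\e$ and $x\in(X\setminus y)^\bullet$. By \eqref{Mecke}, the left side is $\e^{-1}$ times the expected number of crowded pairs. Similarly
\begin{equation}\label{crowdV}
\e\Big\langle\sum_{(y,x)\text{ crowded}}v_\e(y-x)\Big\rangle=\int dX\int V_{X^\bullet}|u|^2\le2\cX .
\end{equation}
By (A2), $v\ge1/C$ on some ball of radius $r_1\le1$ around $0$. Partition $\Lambda$ into congruent cells with side between $r_1\e/4$ and $r_1\e/2$. Let $n_i$ be the number of points in the cell $i$.

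Consider first the crowded pairs with at least one point in a cell where $n_i\ge3$. Each cell is within distance $\e$ of boundedly many cells, so the number of these pairs is at most $C\sum_{n_i\ge3}n_i(n_i-1)$. Every ordered pair inside such a cell is crowded and has $v_\e\ge\e^{-2}/C$. By \eqref{crowdV}, these pairs contribute at most $C\cX$.

Each point $y$ is the first element of boundedly many of the remaining crowded pairs. By \eqref{Mecke} and \eqref{Dyson}, they contribute at most
\[
C\e^{-2}\int dX\int_{\dist(y,X^\bullet)\le\e}|u|^2\le C\int dX\int_{\dist(y,X^\bullet)\le2\e}|\nabla u|^2+V_{X^\bullet}|u|^2 .
\]
In this region $F=1$, so $|\nabla u|^2\le2|D_Xu|^2+C|u|^2$. We conclude with \eqref{rare}.
\end{proof}

\subsection{Binary collisions}
For $x\in X$ with $\theta_x>0$, set
\[
G_x(y)=S(t,x)(y-x)\cdot\nabla f_x(y),\qquad c_x=\frac{\int U_xu}{\int U_xf_x}.
\]
By Lemma~\ref{le.f} and \eqref{ball},
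\begin{equation}\label{Gc}
\|G_x\|_2\le Ch\e\ell^{1/2},\qquad e_x(G_x)\le Ch^2\e,\qquad\e|c_x|^2\le Ce_x(u).
\end{equation}

\begin{lem}\label{le.binary}
For $x\in X^\circ$, the integral over $B_x$ of the bracket in \eqref{Sigma} equals
\[
\frac{g\e}4\int U_x(\dv\bk)|u|^2+\Re\big(\bar c_x\,q_x(G_x,u)\big)+O\big(h\|D_Xu\|_{B_x}^2+h\eta\,e_x(u)\big).
\]
\end{lem}
\begin{proof}
Take $x=0$, drop the index $x$, and write $e=e_0(u)$ and $S_0=S(t,0)$. We replace $\nabla-\bb$ by $\nabla$, $S$ by $S_0$, and $\bk(z)-\bk(0)$ by its linear part. By \eqref{ball} and \eqref{Dyson}, the error is $O(h\eta e)$. The antisymmetric part of $\nabla\bk$ does not contribute, because $v$ is radial. We are left with $\sigma(u,u)$, where
\[
\sigma(u,u')=\int_B S_0\nabla\bar u\cdot\nabla u'-\frac14(S_0z\cdot\nabla v_\e)\,\bar uu' .
\]
Write $u=cf+d$. Then
\[
\sigma(u,u)=\sigma(d,d)+2\Re\big(\bar c\,\sigma(f,u)\big)-|c|^2\sigma(f,f).
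\]
We have $d=f(\phi-c)$ with $\phi=u/f$, and $c$ is a weighted mean of $\phi$. Since $|\nabla f|\le C/|z|$ and $|z||\nabla v_\e|\le C/|z|^2$, inequality \eqref{Hardy} gives
\[
|\sigma(d,d)|\le Ch\|\nabla\phi\|_B^2\le Ch\big(\|D_Xu\|_B^2+\eta^2e\big).
\]

Let $Z=\frac12\e g_\e U$. Apply $S_0z\cdot\nabla$ to the equation $-\Delta f+\frac12v_\e f=Z$:
\[
\Big(-\Delta+\frac12v_\e\Big)G=S_0z\cdot\nabla Z-2S_0:\nabla^2f-\frac12(S_0z\cdot\nabla v_\e)f .
\]
In weak form, this reads
\[
2\sigma(f,u')=q(G,u')+\tr S_0\int Zu'+\int Z\,S_0z\cdot\nabla u' .
\]
Take $u'=u$. Then $\int Zu=c\int Zf$, and the last term is $O(h\e\ell^{-1/2}e^{1/2})$. Take $u'=f$. Then the first and last terms both equal $\int ZG=O(h\e^2/\ell)$. With \eqref{Gc} we obtain
\[
\sigma(u,u)=\sigma(d,d)+\Re\big(\bar c\,q(G,u)\big)+\frac12\tr S_0\,|c|^2\int Zf+O\big(h(\e/\ell)^{1/2}e\big).
\]
Finally $\int Zf=\frac g2\e+O(\e^2/\ell)$ and $c=(1+O(\e/\ell))\int Uu$. Poincar\'e's inequality then gives $\int U|u-c|^2\le Ce/\ell$. Hence
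\[
|c|^2\int Zf=\frac{g\e}2\int U|u|^2+O\big((\e/\ell)^{1/2}e\big).
\]
Since $\tr S_0=\dv\bk+O(h\ell)$ on $B$, the lemma follows.
\end{proof}

\subsection{The two-body corrector}
The term $\Re(\bar c_x\,q_x(G_x,u))$ is linear in the deviation $d$. It is removed by the observable
\[
\cB=\Im\int dX\sum_{x\in X}\theta_x\,\bar c_x\int G_xu .
\]

\begin{lem}\label{le.corr}
We have $\cB=O(h\eta\cA)$ and
\[
\dot\cB=-2\Re\int\sum_{x\in X}\theta_x\,\bar c_x\,q_x(G_x,u)\,dX+O(h\eta\cA).
\]
\end{lem}
\begin{proof}
By linearity we may replace $G_x(y)$ by $h\chi(t,x)G(y-x)$, where $G=z_a\partial_bf$ and $\chi$ is real and bounded together with its first derivatives. We omit the factor $h$. Put $\tilde U=U/\int Uf$ and $\Theta(x,z,Y)=\Psi(Y\cup\{x,x+z\})$. Define the following functions of $(x,Y)$:
\[
c=\int\tilde U\Theta\,dz,\quad c'=\int\tilde U\nabla_z\Theta\,dz,\quad p=\int G\Theta\,dz,\quad p'=\int G\nabla_z\Theta\,dz .
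\]
Let $\omega=\theta_x\chi$, where $\theta_x$ is computed from $\dist(x,Y)$. By \eqref{Mecke},
\[
\e\cB=\Im\int\omega\,\bar cp\,dx\,dY .
\]

When $\theta_x>0$ and $|z|\le\ell$, the pair $\{x,x+z\}$ does not interact with $Y$. Let $K$ be the sum of $-\Delta_x$ and of $H_\e/\e$ acting on $Y$. In this region
\[
i\partial_t\Theta=(K+2\nabla_x\cdot\nabla_z-2\Delta_z+v_\e(z))\Theta .
\]
Therefore
\[
i\partial_tc=Kc+2\dv_xc'+2q_0(\tilde U,\Theta),\qquad i\partial_tp=Kp+2\dv_xp'+2q_0(G,\Theta).
\]
Write $\nabla'$ for the gradient in $(x,Y)$. Integration by parts gives
\[
\e\dot\cB=\Im\int(\partial_t\omega)\,\bar cp-\Re\int\big(2\omega\,\bar c\,q_0(G,\Theta)+\mathcal R\big),
\]
with
\[
\mathcal R=\nabla'\omega\cdot(\bar c\,\nabla'p-p\,\nabla'\bar c)-2\nabla_x(\omega\bar c)\cdot p'+2\bar c'\cdot\nabla_x(\omega p)-2\omega p\,\overline{q_0(\tilde U,\Theta)} .
\]
The middle term of $\e\dot\cB$ is the one in the statement. We estimate the others.

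We have $|\nabla'\omega|\le C/\ell$. The only components of $\nabla'\omega$ are along $x$ and, if $\dist(x,Y)\le5\ell$, along the point $x^*\in Y$ nearest to $x$. From now on $\nabla'$ denotes these components only. Set
\[
e(x,Y)=\int_{|z|\le\ell}\big(|\nabla_z\Theta|^2+v_\e|\Theta|^2+|\nabla'\Theta|^2\big)\,dz .
\]
By \eqref{ball}, $\|\Theta\|_{B_0}^2\le C\ell^3\e^{-1}e$. Also $\|G\|_2\le C\e\ell^{1/2}$, $\|\tilde U\|_2+\ell\|\nabla\tilde U\|_2\le C\ell^{-3/2}$ and $v_\e\tilde U=0$. Thus, up to a factor $Ce^{1/2}$,
\begin{gather*}
|c|\lesssim\e^{-1/2},\qquad|c'|+|\nabla'c|\lesssim\ell^{-3/2},\qquad|q_0(\tilde U,\Theta)|\lesssim\ell^{-5/2},\\
|p|\lesssim\e^{1/2}\ell^2,\qquad|p'|+|\nabla'p|\lesssim\e\ell^{1/2}.
\end{gather*}
It follows that $|cp|\le C\ell^2e$ and $|\mathcal R|\le C(\e/\ell)^{1/2}e$. Both are at most $C\eta e$.

It remains to check that
\[
\e^{-1}\int_{\theta_x>0}e\,dx\,dY\le C\cA .
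\]
Apply \eqref{Mecke} twice. The left side becomes $\e$ times the integral in $X$ of a sum over ordered pairs $(x,y)$ in $X$, such that $|x-y|\le\ell$ and all other points are at distance more than $4\ell$ from $x$. Each term is bounded by a constant times
\[
|\nabla_x\Psi|^2+|\nabla_y\Psi|^2+v_\e(x-y)|\Psi|^2+1_{|x-x^*|\le5\ell}\,|\nabla_{x^*}\Psi|^2 .
\]
A point belongs to at most two such ordered pairs. Different unordered pairs are at distance at least $3\ell$ from each other, so a point plays the role of $x^*$ within distance $5\ell$ for boundedly many of them. The total is therefore at most $C\langle H_\e\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr.flux}]
Outside $\bigcup_{x\in X^\circ}B_x$, the first term of \eqref{Sigma} is $O(h|D_Xu|^2)$. The second term only involves $x\in X^\bullet$ there, and Lemma~\ref{le.crowd} bounds it. Inside these balls we apply Lemma~\ref{le.binary}. Altogether
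\[
\Sigma=\frac g4\cP[\dv\bk]+\Re\int\sum_{x\in X^\circ}\bar c_x\,q_x(G_x,u)\,dX+O\big(h(\cX+\eta\cA)\big).
\]
If $0<\theta_x<1$, then $x\in X^\bullet$ and $F=1$ on $B_x$. By \eqref{Gc},
\[
|\bar c_x\,q_x(G_x,u)|\le Ch\,e_x(u)\le Ch\int_{B_x}|D_Xu|^2+V_{X^\bullet}|u|^2+|u|^2 .
\]
These balls are disjoint, so by \eqref{rare} their total contribution is $O(h(\cX+\eta\cA))$. We may thus replace the sum over $X^\circ$ by the sum with weights $\theta_x$. Lemma~\ref{le.corr} concludes the proof.
\end{proof}

\section{Complements}\label{se.compl}

\subsection{Examples}\label{se.ex}
Let $\varphi_0$ satisfy $|\varphi_0|+|\nabla\varphi_0|\le M$. Consider the normalized Jastrow state
\[
\Psi^{\varphi_0}(X)=\mathrm{const}\cdot\prod_{x\in X}\varphi_0(x)\prod_{\{x,x'\}\subset X}f(x-x').
\]

\begin{prop}\label{pr.data}
Assume (A1), and let $0\le\rho\le M$ and $|\bb|\le M$. For $\Psi^{\varphi_0}$ we have $\cW\le C\eta^2L^3$ and
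\[
\cE\le\int|(\nabla-\bb)\varphi_0|^2+\frac g2\int(|\varphi_0|^2-\rho)^2+C\eta L^3 .
\]
In particular, with $\rho=0$ and $\bb=0$, $\langle H_\e\rangle\le E(\varphi_0)+C\eta L^3$.
\end{prop}
\begin{proof}
Here $u=\varphi_0J\,\Psi(X)$ with $J=\prod_{x\in X}f_x\le1$. For $G\ge0$, formula \eqref{Mecke} gives
\[
\Big\langle\sum_xG(x)\Big\rangle\le\e^{-1}\int G|\varphi_0|^2,\qquad\Big\langle\sum_{x\ne x'}G(x)G(x')\Big\rangle\le\Big(\e^{-1}\int G|\varphi_0|^2\Big)^2 .
\]
We have $\int(1-f)\le C\e\ell^2$ and $\int|\nabla f|\le C\e\ell$. Hence, at each point $y$, $\langle1-J^2\rangle\le C\ell^2$ and $\langle|\nabla J|\rangle\le C\ell$. Moreover
\[
\Big\langle|\nabla J|^2+\frac12V_XJ^2\Big\rangle\le\e^{-1}e_0(f)\sup_{B_y}|\varphi_0|^2+C\ell^2\le\frac g2|\varphi_0(y)|^2+C\eta .
\]
Insert these bounds in the definitions of $\cW$ and $\cE$.
\end{proof}

\emph{Gross--Pitaevskii data.} The proposition gives $s=C\e^{1/12}$ in Theorem~\ref{thA} and in case (G). Smooth data on $\mathbb T^3$, with or without vortex lines, produce global smooth solutions of \eqref{GP} by \cite{Bo}. Their periodic extensions satisfy the assumption of Theorem~\ref{thA} for every integer $L$, with the same $M$.

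\emph{Euler data.} In Corollary~\ref{corE}, partition $\Lambda$ into congruent cubes $Q$ of side comparable to $L^{2/3}$, with centres $x_Q$. On $Q$ set
\[
\varphi_0(x)=\sqrt{\rho(0,x)}\;\min\{1,\dist(x,\partial Q)\}\;e^{i\bk(0,x_Q)\cdot(x-x_Q)} .
\]
The square root of the smooth nonnegative function $\bar\rho$ is Lipschitz, so $|\nabla\sqrt\rho|\le C/L$. The integrands in Proposition~\ref{pr.data} are $O(1)$ on a fraction $CL^{-2/3}$ of the volume and $O(L^{-2/3})$ elsewhere. Thus $s=C(\e^{1/12}+L^{-2/3})$.

\emph{Fixed particle number.} The value of $\cE$ on a state is an average of its values on the normalized $n$-particle components. One of these components therefore satisfies the assumption of Theorem~\ref{thB} with the same $s$.

\emph{Release of an external potential.} In case (G) with $\varphi_0>0$, formula \eqref{Eexp} shows that $\cE(0)$ is, up to a constant, the energy in the external potential $\Delta\varphi_0/\varphi_0-g\varphi_0^2$. Any exact grand canonical ground state in this potential minimizes $\cE(0)$, and so satisfies the assumption with $s=C\e^{1/12}$. Theorem~\ref{thB} describes its evolution after the potential is switched off, as long as $\varphi$ does not vanish.

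\subsection{Wigner measures}
Let $W(\xi)=e^{i(a(\xi)+a^*(\xi))/\sqrt2}$. A function $\xi\in C_c^\infty(\R^3)$ is regarded as a function on $\Lambda$ by periodization. Let $\Phi_t$ be the flow of \eqref{GP} on smooth $\mathbb Z^3$-periodic fields. The next statement is a counterpart of the propagation theorem of \cite{AN} in arbitrary volume, for this class of initial states.

\begin{cor}
Assume (A1). Let $\mu_0$ be a Borel probability measure on $C^\infty(\mathbb T^3)$, let $L=L_\e$ be any positive integers, and set
\[
\varrho_\e=\int|\Psi^\varphi\rangle\langle\Psi^\varphi|\,d\mu_0(\varphi).
\]
Then for all $t\ge0$ and $\xi\in C_c^\infty(\R^3)$,
\[
\lim_{\e\to0}\operatorname{Tr}\big[e^{-itH_\e/\e}\varrho_\e e^{itH_\e/\e}\,W(\xi)\big]=\int e^{i\sqrt2\,\Re\int_{\R^3}\bar\xi\varphi}\;d\big((\Phi_t)_*\mu_0\big)(\varphi).
\]
\end{cor}
\begin{proof}
Fix $\varphi$ and put $b=a(\xi)-(\xi,\Phi_t\varphi)$. The state $\Psi_t^\varphi$ is invariant under translations in $\mathbb Z^3$, so each unit cell contributes $\cW(t)/L^3$ to $\cW(t)$. By Theorem~\ref{thA},
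\[
\|b\Psi_t^\varphi\|^2\le C_\xi\,\cW(t)/L^3\to0 .
\]
Also $\|b^*\Psi^\varphi_t\|^2=\|b\Psi^\varphi_t\|^2+\e\|\xi\|_2^2\to0$. The spectral theorem for $b+b^*$ gives the claim when $\mu_0=\delta_\varphi$. The general case follows by dominated convergence.
\end{proof}

\subsection{About the remaining problems}
Our estimates are per unit volume. They resolve a single localized excitation only when $\e^{1/12}L^3\to0$.

At fixed density we prove an error bound, not an exact limit. An exact limit would involve the true equation of state, including the Lee--Huang--Yang correction \cite{FS}.

Theorem~\ref{thA} uses a reference phase, while Theorem~\ref{thB} excludes hard cores and, in case (G), vortices. We do not have a single statement free of all these restrictions.

Finally, \cite{AN} also raises the mean field problem for classical point particles with Coulomb forces in dimension three. That problem is not solved here; see \cite{DJ,NN} for recent progress.

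\appendix
\section{One-particle estimates}

\begin{proof}[Proof of Lemma~\ref{le.f}]
Let $f_0$ be the zero energy scattering solution \cite[Appendix~C]{LSSY}. It is radial, nonnegative, nondecreasing and Lipschitz. It vanishes on the core, solves $-\Delta f_0+\frac12vf_0=0$ outside it, and equals $1-\mathfrak a/|x|$ for $|x|\ge1$. Under (A2) it is positive and $C^2$.

Let $\Gamma=\mathfrak a\e\,|\cdot|^{-1}*U$, so that $-\Delta\Gamma=\frac12\e gU$. By Newton's theorem, $\Gamma=\mathfrak a\e/|z|$ for $|z|\ge\ell$, and $\Gamma=\Gamma(0)\le2\mathfrak a\e/\ell$ for $|z|\le\ell/2$. Set
\[
f=\frac{f_0(\cdot/\e)+\Gamma-\Gamma(0)}{1-\Gamma(0)},\qquad g_\e=\frac g{1-\Gamma(0)} .
\]
Then $f=1$ for $|z|\ge\ell$. Since $\Gamma-\Gamma(0)$ vanishes on the support of $v_\e$, we have $-\Delta f+\frac12v_\e f=\frac12\e g_\e U$ outside the core. This gives \eqref{scat}. For $r\ge\e$,
\[
f'(r)=\frac{\mathfrak a\e}{(1-\Gamma(0))\,r^2}\int_{|z|>r}U\ \ge0 .
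\]
The stated bounds follow from this formula for $r\ge\e$, and by scaling for $r\le\e$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le.Dyson}]
Since $v\neq0$, Poincar\'e's inequality on the unit ball and scaling give
\[
\int_{|z|\le\e}|u|^2\le C\e^2\int_{|z|\le\e}|\nabla u|^2+v_\e|u|^2 .
\]
Let $B$ be a ball of centre $0$ and radius $r\in[\e,10\ell]$. Let $u_B$ be the mean of $u$ on $B$, and put $e=\int_B|\nabla u|^2+v_\e|u|^2$. The Sobolev inequality $\|u-u_B\|_{L^6(B)}^2\le Ce$ gives $\int_{|z|\le\e}|u-u_B|^2\le C\e^2e$. Therefore
\[
|u_B|^2\le Ce/\e,\qquad\int_B|u|^2\le C(r^3/\e+r^2)\,e\le Cr^3e/\e .
\]

For \eqref{Dyson}, choose a maximal $r$-separated subset of $Y$. The balls of radius $2r$ around its points cover $\{\dist(y,Y)\le r\}$ and have bounded overlap. Apply the last inequality to each of them.

Inequality \eqref{Hardy} follows from Hardy's inequality on a ball,
\[
\int_{B_0}|z|^{-2}|\phi|^2\le C\int_{B_0}|\nabla\phi|^2+\ell^{-2}|\phi|^2,
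\]
and Poincar\'e's inequality.

The first term of \eqref{ball} is the case $r=\ell$ above. For the second, write $u=u_B+(u-u_B)$. Use $\|\nabla f\|_2^2\le C\e$ for the first part, and $|\nabla f|\le C/|z|$ with \eqref{Hardy} for the second.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AN} Z.~Ammari, F.~Nier, Mean field propagation of infinite dimensional Wigner measures with a singular two-body interaction potential, arXiv:1111.5918.
\bibitem{BOS} N.~Benedikter, G.~de Oliveira, B.~Schlein, Quantitative derivation of the Gross--Pitaevskii equation, Comm. Pure Appl. Math. 68 (2015).
\bibitem{Bo} J.~Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, Geom. Funct. Anal. 3 (1993).
\bibitem{Br} Y.~Brenier, Convergence of the Vlasov--Poisson system to the incompressible Euler equations, Comm. Partial Differential Equations 25 (2000).
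\bibitem{BS} C.~Brennecke, B.~Schlein, Gross--Pitaevskii dynamics for Bose--Einstein condensates, Anal. PDE 12 (2019).
\bibitem{BGL} D.~Bresch, M.~Gisclon, I.~Lacroix-Violet, On Navier--Stokes--Korteweg and Euler--Korteweg systems: application to quantum fluids models, Arch. Ration. Mech. Anal. 233 (2019).
\bibitem{CSWZ} X.~Chen, S.~Shen, J.~Wu, Z.~Zhang, The derivation of the compressible Euler equation from quantum many-body dynamics, Peking Math. J. 7 (2024).
\bibitem{CSZ} X.~Chen, S.~Shen, Z.~Zhang, On the mean-field and semiclassical limit from quantum $N$-body dynamics, preprint (2023).
\bibitem{CLS} J.~Chong, J.~Lee, Z.~Sun, Derivation of the compressible Euler equations from the dynamics of interacting Bose gas in the hard-core limit regime, preprint (2024).
\bibitem{DFPP} D.-A.~Deckert, J.~Fr\"ohlich, P.~Pickl, A.~Pizzo, Dynamics of sound waves in an interacting Bose gas, Adv. Math. 293 (2016).
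\bibitem{DJ} M.~Duerinckx, P.-E.~Jabin, A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations, arXiv:2608.04104.
\bibitem{Dy} F.~J.~Dyson, Ground-state energy of a hard-sphere gas, Phys. Rev. 106 (1957).
\bibitem{ESY} L.~Erd\H os, B.~Schlein, H.-T.~Yau, Derivation of the Gross--Pitaevskii equation for the dynamics of Bose--Einstein condensate, Ann. of Math. 172 (2010).
\bibitem{FS} S.~Fournais, J.~P.~Solovej, The energy of dilute Bose gases, Ann. of Math. 192 (2020).
\bibitem{GoPa} F.~Golse, T.~Paul, Mean-field and classical limit for the $N$-body quantum dynamics with Coulomb interaction, Comm. Pure Appl. Math. 75 (2022).
\bibitem{LSSY} E.~H.~Lieb, R.~Seiringer, J.~P.~Solovej, J.~Yngvason, The Mathematics of the Bose Gas and its Condensation, Birkh\"auser, 2005.
\bibitem{LY} E.~H.~Lieb, J.~Yngvason, Ground state energy of the low density Bose gas, Phys. Rev. Lett. 80 (1998).
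\bibitem{NY} B.~Nachtergaele, H.-T.~Yau, Derivation of the Euler equations from quantum dynamics, Comm. Math. Phys. 243 (2003).
\bibitem{NN} P.~T.~Nam, T.~T.~Nguyen, Propagation of chaos with singular potentials: a weighted duality approach, arXiv:2611.25687.
\bibitem{OVY} S.~Olla, S.~R.~S.~Varadhan, H.-T.~Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, Comm. Math. Phys. 155 (1993).
\bibitem{OA} OpenAI, Ground-state condensation in the dilute hard-sphere gas, preprint (2026), github.com/openai/math.
\bibitem{PPS} S.~Petrat, P.~Pickl, A.~Soffer, Derivation of the Bogoliubov time evolution for a large volume mean-field limit, Ann. Henri Poincar\'e 21 (2020).
\bibitem{Pi} P.~Pickl, Derivation of the time dependent Gross--Pitaevskii equation with external fields, Rev. Math. Phys. 27 (2015).
\bibitem{Ru} D.~Ruelle, Superstable interactions in classical statistical mechanics, Comm. Math. Phys. 18 (1970).
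\end{thebibliography}
\end{document}
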